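\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathcal H}}
\def\TT{{\mathcal T}}
\def\e{{\mathbf e}}
\def\Id{{\mathrm{Id}}}

\title[Unitary nonlinear Fourier series]{A Carleson theorem for unitary nonlinear Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42A20, 34L25}
\keywords{Nonlinear Fourier series, Carleson's theorem, phase space localization, AKNS systems}

\begin{document}

\begin{abstract}
We prove a weak type $L^2$ maximal inequality for nonlinear Fourier series with values in $SU(2)$, and in unitary groups of any dimension.
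For every square summable coefficient sequence, the partial products converge almost everywhere modulo diagonal factors.
For $SU(2)$, convergence of this kind was known along lacunary subsequences, under smallness and outerness assumptions.
We estimate trees by a variant of the phase space localization of Fraccaroli, Saari and Thiele, and we count them by a supermartingale argument.
\end{abstract}

\maketitle

\section{Introduction}

Given a complex sequence $(F_k)_{k\ge1}$ and a point $\zeta$ of the unit circle, the partial $SU(2)$-valued nonlinear Fourier series is the product
\begin{equation}\label{e:su2}
\begin{pmatrix} a_n&b_n\\ -\overline{b_n}&\overline{a_n}\end{pmatrix}
=\prod_{k=1}^n\frac1{\sqrt{1+|F_k|^2}}
\begin{pmatrix}1&F_k\zeta^k\\ -\overline{F_k}\zeta^{-k}&1\end{pmatrix},
\end{equation}
with $k$ increasing from left to right. It is a discrete form of the scattering transform for the focusing cubic Schr\"odinger equation, and it underlies quantum signal processing; see \cite{Tsai}, \cite{AMT1} and \cite{AT}.
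To first order in $F$, the entry $b_n$ is the partial sum $\sum_{k\le n}F_k\zeta^k$. By Carleson's theorem \cite{Carleson}, these sums satisfy
\begin{equation}\label{e:carleson}
\Big|\Big\{\zeta:\sup_n\Big|\sum_{k\le n}F_k\zeta^k\Big|>\delta\Big\}\Big|\le C\delta^{-2}\sum_k|F_k|^2
\end{equation}
and converge almost everywhere when $F\in\ell^2$.

The nonlinear Carleson problem asks for the corresponding statements about the products. Muscalu, Tao and Thiele \cite{MTTcantor} formulated it for $SU(1,1)$ and solved a Cantor group model. For coefficients in $\ell^p$ with $p<2$ one can sum the multilinear expansion by the method of Christ and Kiselev \cite{CK}; see also \cite{OSTTW}. For $p=2$ the individual terms of the expansion fail the necessary bounds \cite{MTTcounter}.
For $SU(2)$ and $p=2$, the closest result known to us is due to Alexis, Mnatsakanyan and Thiele \cite{AMT2}. They prove that
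\begin{equation}\label{e:functional}
(\overline{a_n}+b_n)(a_n-\overline{b_n})=2|a_n|^2-1+2i\operatorname{Im}(a_nb_n)
\end{equation}
converges almost everywhere along lacunary sequences of $n$, provided that the full series $(a,b)$ has $\|b\|_\infty<2^{-1/2}$ and $\overline a$ is outer.

In this paper we prove the analog of \eqref{e:carleson} for \eqref{e:su2}, together with convergence along the whole sequence, for every $F\in\ell^2$. The argument does not depend on the size of the matrices.

To formulate the result, let $\HH$ be a finite dimensional complex Hilbert space, with inner product linear in the first entry. Fix a unit vector $\e$ and let $Q$ be the orthogonal projection onto $\e^\perp$. Let $N$ be a selfadjoint operator with
\begin{equation}\label{e:N}
Q\le N\le\kappa Q
\end{equation}
for some $\kappa\ge1$, so that in particular $N\e=0$. For unitary operators $V_1,V_2,\dots$ and $x\in\R$, define
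\[
G_n(x)=\prod_{k=1}^n e^{-ikxN}V_ke^{ikxN}.
\]

\begin{theorem}[Main theorem]\label{t:main}
There is an absolute constant $C$ with the following property. Assume \eqref{e:N} and
\[
E:=\sum_{k\ge1}|QV_k\e|^2<\infty .
\]
Then for every interval $I$ of length one and every $\delta>0$,
\begin{equation}\label{e:main}
\big|\{x\in I:\sup_n|QG_n(x)\e|>\delta\}\big|\le C\kappa^2\delta^{-2}E.
\end{equation}
Moreover, for almost every $x\in\R$, the orthogonal projection onto the line $\C\,G_n(x)\e$ converges as $n\to\infty$.
\end{theorem}

The theorem applies to \eqref{e:su2} and to all AKNS systems with skew-Hermitian potentials.

\begin{corollary}\label{c:main}
\textup{(a)} If $F\in\ell^2$, then the entries of \eqref{e:su2} satisfy
\begin{equation}\label{e:su2weak}
\big|\{\zeta:\sup_n|b_n(\zeta)|>\delta\}\big|\le C\delta^{-2}\sum_k|F_k|^2 ,
\end{equation}
and $|a_n|$, $a_nb_n$ and \eqref{e:functional} converge almost everywhere.

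\textup{(b)} Let $D$ be a real diagonal matrix and let $V\in L^2(0,\infty)$ take values in the skew-Hermitian matrices of the same size. Let
\[
\partial_tG(t,x)=G(t,x)\,e^{-itxD}V(t)e^{itxD},\qquad G(0,x)=\Id .
\]
Then
\begin{equation}\label{e:akns}
\big|\{x\in\R:\sup_t\|GDG^{-1}-D\|>\delta\}\big|\le C_D\,\delta^{-2}\|V\|_2^2,
\end{equation}
and $GDG^{-1}$ converges as $t\to\infty$ for almost every $x$.
\end{corollary}

Applying \eqref{e:su2weak} to small multiples of $F$ gives back \eqref{e:carleson}, which our proof does not use. Part (a) says that the matrices \eqref{e:su2} converge after multiplication from the right by suitable diagonal unitary matrices. These cannot be omitted.

\begin{proposition}\label{p:phase}
There is $F\in\ell^2$ such that the matrices \eqref{e:su2} diverge at every point of the circle.
\end{proposition}

Divergence of the phases was discovered for $SU(1,1)$ by Denisov \cite{D1}, \cite{D2}, and the logarithmic growth behind it appears in \cite{MTTcounter}. Proposition \ref{p:phase} is an adaptation of these examples, included for completeness.

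The proof of Theorem \ref{t:main} organizes phase space into trees, as in \cite{Carleson}, \cite{Fefferman}, \cite{LT} and \cite{MTTcantor}. Its starting point is the work of Fraccaroli, Saari and Thiele \cite{FST}, which refines the phase plane projections of \cite{MTTuniform}. They localize a function to a tree by cutting off primitives of its Littlewood--Paley pieces and differentiating again. They show that a supremum size, with no square sum, controls both the localized function and the errors.

This matters here because a supremum size has a nonlinear counterpart: the angle between the left and the right Jost solution at a complex value of the spectral parameter. In a chart of projective space, the angle is comparable to the modulus of a harmonic function, which is available only above the tree. In Section \ref{s:local} we carry out the construction of \cite{FST} for such a function. The resulting Lemma \ref{l:local} is a quantitative statement of the type found in the local theory of conjugate functions \cite[Chapter VII]{Stein}.

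The second ingredient replaces Bessel's inequality in the counting of trees. We use that the entropy of a block of coefficients is superharmonic, and that it is nearly additive when the block is cut at a typical point. Zeros of the Jost function, that is, solitons, contribute with the favorable sign. This is why no outerness assumption is needed. The cuts are chosen by a random dyadic grid, a device we borrow from \cite{NTV}.

For related work on $SU(1,1)$, which we do not treat, we refer to Bessonov and Denisov \cite{BD}, who use entropy functions to study pointwise asymptotics, and to Poltoratski's approach through resonances \cite{P1}, \cite{P2}. See \cite[Section 1.5]{BN} concerning an error in \cite{P1}. A nonlinear Fourier transform with values in larger unitary groups is studied in \cite{ABOT}.

\section{Construction of the localized function}\label{s:local}

The letters $C$ and $c$ denote large and small positive absolute constants that may change from line to line. They do not depend on $\kappa$ or on the dimension of $\HH$. We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$. The outer Lebesgue measure of a set $B$ is $|B|$, and $M$ is the Hardy--Littlewood maximal operator.

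\begin{lemma}\label{l:local}
Let $J$ be an interval of length $H$, let $B\subset J$ and $t:B\to(0,H]$, and put
\[
\Omega=\bigcup_{x\in B}\{s+iy:\ |s-x|<16y,\ \ t(x)/16<y<16H\}.
\]
Let $u:\Omega\to\HH$ be holomorphic and $w:\Omega\to\HH$ antiholomorphic, with $|u-w|\le1$. If
\[
|u(x+it(x))-u(x+iH)|\ge\Lambda>0\quad\text{for all }x\in B,
\]
then $|B|\le C\Lambda^{-8}H$.
\end{lemma}

By scaling we take $H=1$. By exhausting $B$ with an increasing sequence of subsets we assume $\inf t>0$.

\subsection{Construction}
The function
\[
d(s)=\inf_{x\in B}\big(t(x)+|x-s|\big)
\]
is $1$-Lipschitz and bounded away from zero, and $\Omega$ contains the set $\{s+iy: d(s)<16y,\ y<16\}$.
Let $\Omega_0=\{s+iy:d(s)\le6y,\ y\le6\}$. Fix a smooth probability density $\beta$ on $\C$ supported in the disc of radius $1/100$ about zero, and set
\[
\chi(z)=\int_\C 1_{\Omega_0}(z+y\zeta)\beta(\zeta)\,d\zeta,\qquad z=s+iy .
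\]
Then $|\nabla\chi|\lesssim y^{-1}$ and $|\nabla^2\chi|\lesssim y^{-2}$. Moreover $\chi=1$ where $d(s)\le4y$ and $y\le4$, and $\chi$ is supported in the compact set where $d(s)\le7y$ and $y\le7$. On this set $s\in100J$.

Let $h=u-w$ and $f=\chi h$. The disc of radius $y/10$ about a point of the support of $\chi$ lies in $\Omega$, so $|\nabla h|\lesssim y^{-1}$ on this support. As $h$ is harmonic,
\begin{equation}\label{e:layer}
|\Delta f|\lesssim y^{-2},\qquad
\Delta f=0\ \text{ if $y<4$ and $y\notin[d(s)/7,d(s)/4]$}.
\end{equation}
Define
\begin{equation}\label{e:g}
g(s)=\partial_s^2\int_0^4 (\chi h)(s+iy)\,y\,dy+(y\partial_yf-f)(s+4i).
\end{equation}
This is the construction of \cite{FST} for the Littlewood--Paley pieces $y^2\partial_s^2h$. Their second primitives are cut off and differentiated twice, and a term for the top scale is added.
Integration by parts in $y$ gives
\[
g(s)=\int_0^4y\,\Delta f(s+iy)\,dy .
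\]
Hence \eqref{e:layer} implies $|g|\lesssim1_{100J}$.

\subsection{Proof of Lemma \ref{l:local}}
Let $x\in B$ and $z_0=x+iy_0$ with $t(x)\le y_0\le1$. Near $z_0$ we have $f=h$, so $\partial_zf(z_0)=u'(z_0)$. Since $f$ is smooth and compactly supported in the upper half-plane,
\[
u'(z_0)=\frac1{4\pi}\iint\frac{\Delta f(z)}{z_0-z}\,ds\,dy,\qquad
0=\frac1{4\pi}\iint\frac{\Delta f(z)}{z_0-\overline z}\,ds\,dy .
\]
Subtracting, we obtain
\[
u'(z_0)=\frac i{2\pi}\iint\frac{y\,\Delta f(s+iy)}{(z_0-s)^2+y^2}\,ds\,dy .
\]
The region $y\ge4$ contributes $O(1)$. On the rest of the support of $\Delta f$,
\[
y\le d(s)/4\le(y_0+|x-s|)/4\le|z_0-s|/2 .
\]
There we replace $((z_0-s)^2+y^2)^{-1}$ by $(z_0-s)^{-2}$, with an error $O(y^2|z_0-s|^{-4})$. Writing $\mathcal Cg(z)=\frac1{2\pi i}\int\frac{g(s)}{s-z}\,ds$ and using \eqref{e:layer}, we get
\[
|u'(z_0)+(\mathcal Cg)'(z_0)|\lesssim1+\int_{100J}\frac{d(s)^2}{|z_0-s|^4}\,ds .
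\]
We integrate over $t(x)\le y_0\le1$ and use $d(s)\le t(x)+|x-s|$. This gives
\begin{equation}\label{e:three}
\Lambda\lesssim1+\sup_{y>0}|\mathcal Cg(x+iy)|+\int_{100J}\frac{d(s)^2\,ds}{(d(s)+|x-s|)^3}.
\end{equation}
The second term has $L^8$ norm $O(\|g\|_8)=O(1)$, by the theorem of M.~Riesz for Hilbert space valued functions and the maximal theorem. The third term is a Marcinkiewicz integral. Its integral against $v\ge0$ is at most $C\int_{100J}Mv\lesssim\|v\|_{8/7}$, so its $L^8$ norm is also $O(1)$. Chebyshev's inequality on $J$ proves the lemma. \qed

\section{Construction of the trees}

We turn to \eqref{e:main}. A translation of $x$ conjugates each $V_k$ by a unitary operator fixing $\e$, so we take $I=[0,1]$. By monotone convergence we assume $V_k=\Id$ for $k>n_*$. We also assume $\delta<1$ and $E\le1/6$, since \eqref{e:main} is trivial otherwise. These assumptions hold until the end of Section \ref{s:main}.

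\subsection{Jost solutions}
Put $U_k=V_k^{-1}$ for $k\ge1$ and $U_k=\Id$ for $k\le0$. For integers $m\le n$ and $z=x+iy$ with $y\ge0$, define
\[
T_{n,m}(z)=U_ne^{izN}U_{n-1}e^{izN}\cdots U_{m+1}e^{izN}.
\]
This is a contraction, and it is unitary if $y=0$. Since $e^{izN}\e=\e$, the vectors
\[
\psi_n(z)=T_{n,-\infty}(z)\e,\qquad \phi_n(z)=T_{\infty,n}(z)^*\e
\]
are well defined. The first is holomorphic and the second antiholomorphic in $z$.
We have $T_{n,0}(x)=e^{inxN}G_n(x)^{-1}$, and $|QW\e|=|QW^{-1}\e|$ for every unitary $W$. Therefore
\begin{equation}\label{e:Gpsi}
|QG_n(x)\e|=|Q\psi_n(x)|.
\end{equation}

For an interval of integers $\omega=(m,n]$, let
\[
\alpha_\omega(z)=\langle T_{n,m}(z)\e,\e\rangle,\qquad
A_\omega=-\log|\alpha_\omega|^2,\qquad
E_\omega=\sum_{k\in\omega}|QU_k\e|^2 .
\]
We call $A_\omega$ the entropy of $\omega$. It is nonnegative and superharmonic. For $\omega=\Z$ we drop the subscript. Then $\alpha=\langle\psi_n,\phi_n\rangle$ for all $n$, and so
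\begin{equation}\label{e:norms}
|\alpha|\le|\psi_n|\le1,\qquad|\alpha|\le|\phi_n|\le1 .
\end{equation}
Finally, set
\[
\ell=1-|\alpha|^2,\qquad\varepsilon_n=|Q\psi_n|^2+|Q\phi_n|^2 .
\]

\begin{lemma}\label{l:basic}
Let $z=x+iy$. If $y\ge1$, then
\begin{equation}\label{e:top}
A_\omega(z)\le6E_\omega .
\end{equation}
If $0<y\le16$ and $m\le n$, then
\begin{align}
\sum_{k\in\Z}\varepsilon_k(z)&\lesssim\ell(z)/y,\label{e:diss}\\
|\nabla\psi_n(z)|+|\nabla\phi_n(z)|&\lesssim\ell(z)^{1/2}/y,\label{e:grad}\\
|\psi_n(z)-T_{n,m}(x)\psi_m(z)|&\lesssim\kappa\,\big(\ell(z)\,y\,(n-m)\big)^{1/2}.\label{e:stab}
\end{align}
\end{lemma}

\begin{proof}
For $y\ge1$ we have $|Q\psi_k|\le|QU_k\e|+e^{-1}|Q\psi_{k-1}|$, and hence $\sum_k|Q\psi_k|^2\le3E$. Also $|\psi_k|^2-|\psi_{k+1}|^2\le|Q\psi_k|^2$, and $\psi_k\to\alpha\e$ as $k\to\infty$. Thus $\ell\le3E\le1/2$ and $A\le6E$. Replacing $U_k$ by $\Id$ for $k\notin\omega$ gives \eqref{e:top}.

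Since $N\ge Q$,
\begin{align*}
|\psi_k|^2-|\psi_{k+1}|^2&\ge(1-e^{-2y})|Q\psi_k|^2,\\
|\phi_{k+1}|^2-|\phi_k|^2&\ge(e^{2y}-1)|Q\phi_k|^2 .
\end{align*}
Summing in $k$ and using \eqref{e:norms} proves \eqref{e:diss}.

Choose a unit vector $\xi$ with $\langle\psi_n(z),\xi\rangle=|\psi_n(z)|$. The harmonic function $1-\operatorname{Re}\langle\psi_n,\xi\rangle$ is at least $\frac12|\psi_n-\xi|^2$, and at $z$ it is at most $\ell(z)$. By Harnack's inequality, $|\psi_n-\xi|^2\lesssim\ell(z)$ on the disc of radius $y/2$ about $z$. Cauchy's estimate gives \eqref{e:grad} for $\psi_n$. The proof for $\phi_n$ is the same.

Finally, telescoping gives
\[
\psi_n(z)-T_{n,m}(x)\psi_m(z)=\sum_{k=m}^{n-1}T_{n,k}(x)(e^{-yN}-\Id)\psi_k(z).
\]
The $k$-th summand has norm at most $\kappa y|Q\psi_k(z)|$. Now \eqref{e:stab} follows from the Cauchy--Schwarz inequality and \eqref{e:diss}.
\end{proof}

\subsection{Size}
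For nonzero vectors, let
\[
\rho(\psi,\phi)=\Big(1-\frac{|\langle\psi,\phi\rangle|^2}{|\psi|^2|\phi|^2}\Big)^{1/2}.
\]
This is the norm of the difference of the orthogonal projections onto $\C\psi$ and $\C\phi$. It is therefore a unitarily invariant metric on lines. It satisfies $\rho(\psi,\phi)\le|\psi-\phi|/|\psi|$ and $\rho(\psi,\e)=|Q\psi|/|\psi|$. For a unit vector $\xi$, the affine chart $\pi_\xi(\psi)=\psi/\langle\psi,\xi\rangle$ satisfies
\begin{equation}\label{e:chart}
c\rho(\psi,\phi)\le|\pi_\xi(\psi)-\pi_\xi(\phi)|\le C\rho(\psi,\phi)
\end{equation}
whenever $\rho(\psi,\xi),\rho(\phi,\xi)\le1/2$. Only three vectors are involved, so the constants are absolute.
Where $\alpha(z)\ne0$, we define the size
\[
S(n,z)=\rho(\psi_n(z),\phi_n(z)).
\]
By \eqref{e:norms}, $S(n,z)^2\le\ell(z)$.

\begin{lemma}\label{l:add}
There is $c_0>0$ such that the following holds at every $z$ with $\ell(z)\le1/4$. If $m<n$ and $\varepsilon_m,\varepsilon_n\le c_0$, then
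\begin{equation}\label{e:sizeA}
S(k,z)^2\le A_{(m,n]}+C(\varepsilon_m+\varepsilon_n),\qquad m\le k\le n.
\end{equation}
If in addition $m<k<n$ and $\varepsilon_k\le c_0$, then
\begin{equation}\label{e:add}
|A_{(m,n]}-A_{(m,k]}-A_{(k,n]}|\le C(\varepsilon_m+\varepsilon_k+\varepsilon_n).
\end{equation}
\end{lemma}

\begin{proof}
Write $T=T_{n,m}(z)$ and $K_k=-\log|\psi_k|^2$. By \eqref{e:norms}, the inner products of $\psi_m$, $\psi_n$ and $\phi_n$ with $\e$ have modulus at least $1/2$ if $c_0$ is small. From
\[
\phi_m=\langle\phi_n,\e\rangle T^*\e+T^*Q\phi_n
\]
we get $|QT^*\e|\le2(|Q\phi_m|+|Q\phi_n|)$. Hence the last term in
\[
\langle\psi_n,\e\rangle=\langle\psi_m,\e\rangle\,\alpha_{(m,n]}+\langle Q\psi_m,QT^*\e\rangle
\]
is $O(\varepsilon_m+\varepsilon_n)$. We take logarithms of absolute values and use $|\langle\psi_k,\e\rangle|^2=|\psi_k|^2-|Q\psi_k|^2$. For small $c_0$ this gives
\begin{equation}\label{e:AK}
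A_{(m,n]}=K_n-K_m+O(\varepsilon_m+\varepsilon_n).
\end{equation}
Three applications of \eqref{e:AK} prove \eqref{e:add}.

Next put
\[
R_k=-\log(1-S(k,z)^2)=A-K_k+\log|\phi_k|^2 .
\]
Both $K_k$ and $|\phi_k|$ are nondecreasing in $k$. For $m\le k\le n$ it follows that
\[
S(k,z)^2\le R_k\le R_n+K_n-K_m .
\]
Since $S(n,z)\le1/2$ and $S(n,z)\le\rho(\psi_n,\e)+\rho(\e,\phi_n)$, we have $R_n\lesssim\varepsilon_n$. With \eqref{e:AK} this proves \eqref{e:sizeA}.
\end{proof}

\subsection{Selection}
Fix $0<\lambda\le\lambda_0$, where $\lambda_0\le1/4$ is a sufficiently small absolute constant. Let $X$ be the compact set of those $x\in[0,1]$ for which
\begin{equation}\label{e:X}
\ell(s+iy)\le\lambda/2\quad\text{whenever }|s-x|\le17y,\ 0<y\le16 .
\end{equation}

\begin{lemma}\label{l:X}
We have $|[0,1]\setminus X|\lesssim E/\lambda$.
\end{lemma}

\begin{proof}
Map the upper half-plane conformally to the unit disc, sending $i$ to $0$. Factor $\alpha$ into a zero-free function $\alpha^0$ with $|\alpha^0|\le1$ and a Blaschke product with zeros $\zeta_k$. By \eqref{e:top}, $\zeta_k\neq0$. Use $1-\prod t_k\le\sum(1-t_k)$ for $t_k\in[0,1]$, and $|1-r\zeta|\ge|1-\zeta|/2$ for $0\le r\le1$ and $|\zeta|\le1$. We obtain
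\[
1-|\alpha(\zeta)|^2\le-\log|\alpha^0(\zeta)|^2+4\sum_k(1-|\zeta_k|^2)\frac{1-|\zeta|^2}{\big|\zeta-\zeta_k/|\zeta_k|\big|^2}.
\]
The right-hand side is nonnegative and harmonic, and at the origin it is at most $4A(i)\le24E$. It is thus the Poisson integral of a measure of mass $O(E)$. The lemma follows from the weak type $(1,1)$ bound for the nontangential maximal function.
\end{proof}

For integers $j\ge0$, set
\[
\sigma_j=2^{-j}\lambda^{1/2},\qquad L_j=C_14^j,
\]
where the absolute constant $C_1\ge32$ will be chosen in Section \ref{s:count}.

\begin{definition}
A triple $(n,s,y)$ with $0\le n\le n_*$ and $0<y\le16$ is $j$-heavy if $\operatorname{dist}(s,X)\le16y$ and $S(n,s+iy)\ge\sigma_j$. The $j$-tree with top $P=(n_P,s_P,y_P)$ consists of all $(n,s,y)$ with
\begin{equation}\label{e:tree}
y\le y_P,\qquad|s-s_P|<5y_P,\qquad|n-n_P|<4L_j/y .
\end{equation}
\end{definition}

By \eqref{e:X}, no triple is $0$-heavy. For fixed $j$, select a $j$-heavy triple of maximal height $y$, remove the $j$-tree with this top from the set of $j$-heavy triples, and repeat. The maximum is attained at each step, because the remaining triples with height above any fixed positive bound, that bound included, form a compact set. Let $\TT_j$ be the finite or infinite sequence of selected tops. In the next section we prove
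\begin{equation}\label{e:count}
\sum_{P\in\TT_j}y_P\le C8^jE/\lambda .
\end{equation}
In particular, the selection stops or the selected heights tend to zero. In both cases every $j$-heavy triple lies in a $j$-tree with top in $\TT_j$.

\section{Proof of inequality \texorpdfstring{\eqref{e:count}}{(\ref{e:count})}}\label{s:count}

Fix $j$ and write $\sigma=\sigma_j$ and $L=L_j$. It suffices to treat the first $r$ selected tops $(n_k,s_k,y_k)$, $1\le k\le r$, for finite $r$. Note that $y_1\ge\dots\ge y_r$. Let $I_k$ be the interval with center $s_k$ and radius $c_12^{-j}y_k$. By \eqref{e:X} and \eqref{e:grad}, we can fix $c_1\le1$ so that
\begin{equation}\label{e:Ik}
S(n_k,z)\ge\sigma/2,\qquad\ell(z)\le\lambda,\qquad z\in I_k+iy_k .
\end{equation}

We introduce two independent random objects. The first is a path. Let $y_0=32$ and $Z_k=x_k+iy_k$, where $x_0=0$ and the increments $x_k-x_{k-1}$ are independent, with density given by the Poisson kernel at height $y_{k-1}-y_k$. An increment is zero if this height is zero. Let $H_k$ be the event $x_k\in I_k$. The density of $x_k$ is the Poisson kernel at height $32-y_k\in[16,32]$, so
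\begin{equation}\label{e:hit}
\mathbb P(H_k)\ge c2^{-j}y_k .
\end{equation}
Since $\alpha_\omega$ is holomorphic and bounded by one, $\log|\alpha_\omega|$ is at most its Poisson integral over any lower horizontal line. Hence $A_\omega(Z_k)$ is a nonnegative supermartingale. We give all functions the value zero at $Z_\infty$, which preserves this property.

The second object is a grid. Take a power of two $W\ge2L/y_r$. Translate the dyadic intervals of integers of length at most $W$ by an integer chosen uniformly from $[0,W)$. Let $\omega_k$ be the grid interval with
\[
n_k\in\omega_k,\qquad L/y_k\le|\omega_k|<2L/y_k .
\]
Then $|\omega_k|\ge2$. For a grid interval $\omega=(m,n]$ of length at least two, with halves $\omega^-$ and $\omega^+$, put
\[
\varepsilon_\omega=\varepsilon_m+\varepsilon_{(m+n)/2}+\varepsilon_n,\qquad
\Delta_\omega=|A_\omega-A_{\omega^-}-A_{\omega^+}| .
\]

Call an index $k$ \emph{active} if $H_k$ occurs and
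\begin{equation}\label{e:active}
\sum_{\omega\supset\omega_k}\varepsilon_\omega(Z_k)\le c_2\sigma^2 .
\end{equation}
By Lemma \ref{l:add} and \eqref{e:Ik}, we can fix $c_2$ so small that every active $k$ satisfies
\begin{equation}\label{e:gain}
A_{\omega_k}(Z_k)\ge\frac{\sigma^2}8,\qquad
\sum_{\omega\supsetneq\omega_k}\Delta_\omega(Z_k)\le\frac{\sigma^2}{16}.
\end{equation}
Call $k$ \emph{new} if it is active and there is no active $k'<k$ with $\omega_{k'}\subset\omega_k$. Let $\nu$ be the number of new indices.

\begin{lemma}\label{l:upper}
We have $\mathbb E\nu\le96E/\sigma^2$.
\end{lemma}

\begin{proof}
Fix the grid. For a grid interval $\omega$, let $\tau_\omega$ be the least active $k$ with $\omega_k\subset\omega$, or $\infty$ if there is none. This is a stopping time, and it is infinite if $|\omega|=1$. For $|\omega|\ge2$ put $\tau'_\omega=\min(\tau_{\omega^-},\tau_{\omega^+})$.

If $\omega_{k'}\subsetneq\omega_k$, then $y_{k'}>y_k$ and so $k'<k$. Thus $\tau_\omega=\tau'_\omega$ whenever $\tau'_\omega$ is finite. For the same reason, the event
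\[
O_\omega=\{\tau_\omega<\tau'_\omega=\infty\}
\]
occurs exactly when $\omega=\omega_k$ for a new index $k$, which is then $\tau_\omega$. Hence $\sum_\omega1_{O_\omega}=\nu$. By \eqref{e:gain},
\[
A_\omega(Z_{\tau_\omega})\ge A_{\omega^-}(Z_{\tau'_\omega})+A_{\omega^+}(Z_{\tau'_\omega})-\Delta_\omega(Z_{\tau'_\omega})+\frac{\sigma^2}81_{O_\omega}.
\]
Put $Y_\omega=\mathbb EA_\omega(Z_{\tau_\omega})$. Since $\tau'_\omega\le\tau_{\omega^\pm}$, optional stopping yields
\[
Y_\omega\ge Y_{\omega^-}+Y_{\omega^+}+\mathbb E\Big(\frac{\sigma^2}81_{O_\omega}-\Delta_\omega(Z_{\tau'_\omega})\Big).
\]

We sum this over all grid intervals of length at least two. Only finitely many contribute. If $\tau'_\omega=k$ is finite, then $k$ is new and $\omega\supsetneq\omega_k$. By \eqref{e:gain}, the terms $\Delta_\omega(Z_{\tau'_\omega})$ therefore add up to at most $\nu\sigma^2/16$. Using optional stopping once more and then \eqref{e:top}, we conclude
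\[
\frac{\sigma^2}{16}\,\mathbb E\nu\le\sum_{|\omega|=W}Y_\omega\le\sum_{|\omega|=W}A_\omega(32i)\le6E .
\]
Averaging over the grid proves the lemma.
\end{proof}

\begin{lemma}\label{l:lower}
If $C_1$ is large enough, then $\mathbb E\nu\ge\frac14\sum_k\mathbb P(H_k)$.
\end{lemma}

\begin{proof}
Fix $k$ and a path in $H_k$. Consider the grid interval of length $2^m\ge2$ containing $n_k$. Each of its endpoints, and also its midpoint, is uniformly distributed on a set of $2^m$ integers. By \eqref{e:diss} and \eqref{e:Ik}, the average over grids of the left-hand side of \eqref{e:active} is at most
\[
3\sum_{2^m\ge L/y_k}2^{-m}\sum_n\varepsilon_n(Z_k)\le\frac{C\lambda}L=\frac{C\sigma^2}{C_1}.
\]
We fix $C_1$ so that this is at most $c_2\sigma^2/2$. By Markov's inequality, $k$ is active with probability at least $\mathbb P(H_k)/2$.

For an index $k'$, let $\mathcal N(k')$ be the set of $k>k'$ with $|n_k-n_{k'}|<2L/y_k$. If $k$ is active but not new, then $H_{k'}\cap H_k$ occurs for some $k'$ with $k\in\mathcal N(k')$. Thus
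\begin{equation}\label{e:bonf}
\mathbb E\nu\ge\frac12\sum_k\mathbb P(H_k)-\sum_{k'}\sum_{k\in\mathcal N(k')}\mathbb P(H_{k'}\cap H_k).
\end{equation}

No top lies in the tree of an earlier top. Hence $|s_k-s_{k'}|\ge5y_{k'}$ for $k\in\mathcal N(k')$, and $I_k$ has distance at least $3y_{k'}$ from $I_{k'}$. If $k<k''$ both belong to $\mathcal N(k')$, then $|n_k-n_{k''}|<4L/y_{k''}$, and so $|s_k-s_{k''}|\ge5y_k$. The intervals $I_k$ with $k\in\mathcal N(k')$ are therefore pairwise disjoint. The Poisson kernel at any height up to $y_{k'}$ is bounded by $y_{k'}/(\pi s^2)$ at $s\ne0$. It follows that
\[
\sum_{k\in\mathcal N(k')}\mathbb P(H_k\mid H_{k'})\le\int_{|s|\ge3y_{k'}}\frac{y_{k'}}{\pi s^2}\,ds=\frac2{3\pi}<\frac14 .
\]
Inserting this into \eqref{e:bonf} proves the lemma.
\end{proof}

The two lemmas and \eqref{e:hit} give $\sum_ky_k\lesssim2^jE/\sigma_j^2=8^jE/\lambda$. This proves \eqref{e:count}.

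\section{Proof of inequality \texorpdfstring{\eqref{e:main}}{(\ref{e:main})}}\label{s:main}

For $x\in X$ and $0\le n\le n_*$, let $\eta_j(n,x)$ be the largest height $y$ of a $j$-heavy triple $(n,s,y)$ with $|s-x|\le16y$. It is zero if there is no such triple. Thus
\begin{equation}\label{e:light}
S(n,s+iy)<\sigma_j\quad\text{if }|s-x|\le16y,\quad\eta_j(n,x)<y\le16 .
\end{equation}
For $Y\subset(0,1]$, define
\[
\operatorname{osc}(n,x,Y)=\sup_{y,y'\in Y}\rho\big(\psi_n(x+iy),\psi_n(x+iy')\big),
\]
with value zero if $Y$ is empty. We prove one bound for short ranges of scales and one for whole trees.

\begin{lemma}\label{l:short}
If $x\in X$ and $2\eta_j(n,x)<y\le y'\le1$, then
\[
\operatorname{osc}(n,x,[y,y'])\lesssim\sigma_j\log(y'/y).
\]
\end{lemma}

\begin{proof}
Let $z=x+it$ with $y\le t\le y'$, and let $\xi=\psi_n(z)/|\psi_n(z)|$. Consider the disc of radius $t/2$ about $z$. By \eqref{e:grad}, \eqref{e:X} and \eqref{e:light}, both $\psi_n$ and $\phi_n$ are within $\rho$-distance $C\lambda^{1/2}\le1/2$ of $\xi$ on this disc. By \eqref{e:chart} and \eqref{e:light}, the harmonic function $\pi_\xi(\psi_n)-\pi_\xi(\phi_n)$ is $O(\sigma_j)$ there. Its $\partial_z$ derivative at $z$ is the derivative of $\pi_\xi(\psi_n)$, which is therefore $O(\sigma_j/t)$. So the curve $t\mapsto\C\psi_n(x+it)$ has speed $O(\sigma_j/t)$, and we integrate in $t$.
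\end{proof}

\begin{lemma}\label{l:long}
Let $0\le n\le n_*$ and $j\ge0$, and let $J$ be an interval of length $H\le1$. For all $x\in J\cap X$ outside a set of measure at most $C16^{-j}H$,
\[
\operatorname{osc}\big(n,x,(16\eta_j(n,x),H]\big)\le2\cdot2^{-j/2}\lambda^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the set of $x\in J\cap X$ for which the inequality fails. For $x\in B$, let $t(x)$ be the largest $t\le H$ with
\[
\rho\big(\psi_n(x+it),\psi_n(x+iH)\big)=2^{-j/2}\lambda^{1/2}=2^{j/2}\sigma_j .
\]
By continuity $t(x)$ exists, and $t(x)>16\eta_j(n,x)$. Define $\Omega$ as in Lemma \ref{l:local}. By \eqref{e:light}, we have $S(n,\cdot)<\sigma_j$ on $\Omega$.

Fix $x_*\in B$ and let $\xi$ be a unit vector parallel to $\psi_n(x_*+iH)$. Every point of $\Omega$ is joined to one of the segments $x+i[t(x),H]$ by a path of bounded hyperbolic length in the cone \eqref{e:X} over $x$. The same is true of the points $x+iH$ and $x_*+iH$. By \eqref{e:grad} and the maximality of $t(x)$, both $\psi_n$ and $\phi_n$ stay within $\rho$-distance $C\lambda^{1/2}\le1/2$ of $\xi$ on $\Omega$.

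In view of \eqref{e:chart}, Lemma \ref{l:local} applies to
\[
u=\frac{\pi_\xi(\psi_n)}{C\sigma_j},\qquad w=\frac{\pi_\xi(\phi_n)}{C\sigma_j},\qquad\Lambda=c2^{j/2}.
\]
It gives $|B|\lesssim16^{-j}H$.
\end{proof}

We now define the exceptional set. For each $j\ge0$ and $P\in\TT_{j+1}$, cover the interval $|x-s_P|\le21y_P$ by $O(1)$ intervals of length $H=y_P/16$. Apply Lemma \ref{l:long} to each of them, with parameters $n_P$ and $j$. Let $X'$ be what remains of $X$ after removing all the resulting exceptional sets. By Lemma \ref{l:X} and \eqref{e:count},
\begin{equation}\label{e:exc}
|[0,1]\setminus X'|\lesssim\frac E\lambda+\sum_{j\ge0}16^{-j}8^{j+1}\frac E\lambda\lesssim\frac E\lambda .
\end{equation}

Fix $x\in X'$ and $0\le n\le n_*$. With the convention $1/0=\infty$, define
\[
t_j=\max_{0\le m\le n_*}\min\big(\eta_j(m,x),\,|n-m|^{-1}\big).
\]
Then $0=t_0\le t_1\le\dots\le16$ and $\eta_j(n,x)\le t_j$.

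\begin{lemma}\label{l:step}
For every $j\ge0$,
\[
\operatorname{osc}\big(n,x,(16t_j,16t_{j+1}]\cap(0,1]\big)\lesssim\kappa\,2^{-j/2}\lambda^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $t_{j+1}>0$. There is a $(j+1)$-heavy triple $(m,s,y)$ with
\[
y\ge t_{j+1},\qquad|s-x|\le16y,\qquad|n-m|\le1/t_{j+1}.
\]
It lies in the tree of some $P\in\TT_{j+1}$. By \eqref{e:tree}, there is an absolute constant $C_2\ge16$ such that
\[
t_{j+1}\le y_P,\qquad|x-s_P|\le21y_P,\qquad|n-n_P|\le C_24^j/t_{j+1}.
\]
Put $b=t_{j+1}/(C_216^j)$. Then
\begin{equation}\label{e:b}
b\le y_P/16\le1,\qquad b\,|n-n_P|\le4^{-j}.
\end{equation}
By Lemma \ref{l:short}, the part of our interval where the height is at least $b$ contributes $O((j+1)\sigma_j)$, which is acceptable.

It remains to treat $Y=(16t_j,b]$, assuming $b>16t_j$. By \eqref{e:b}, we have $|n-n_P|^{-1}\ge b>t_j$. The definition of $t_j$ then forces $\eta_j(n_P,x)\le t_j$. Hence
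\[
Y\subset(16\eta_j(n_P,x),\,y_P/16],
\]
and since $x\in X'$,
\[
\operatorname{osc}(n_P,x,Y)\le2\cdot2^{-j/2}\lambda^{1/2}.
\]
To pass from $n_P$ to $n$ we use \eqref{e:stab}. The operator $T_{n,m}(x)$ in that inequality is unitary and independent of the height, so it preserves oscillations. Thus
\[
|\operatorname{osc}(n,x,Y)-\operatorname{osc}(n_P,x,Y)|\lesssim\kappa\big(\lambda b\,|n-n_P|\big)^{1/2}\le\kappa2^{-j}\lambda^{1/2}.
\]
This proves the lemma.
\end{proof}

At heights in $(16\sup_jt_j,1]$, Lemma \ref{l:short} applies for every $j$, so the line $\C\psi_n(x+iy)$ is constant there. This line depends continuously on $y\in[0,1]$. Summing Lemma \ref{l:step} over $j$ therefore gives
\[
\rho\big(\psi_n(x),\psi_n(x+i)\big)\lesssim\kappa\lambda^{1/2}.
\]
By \eqref{e:diss} and \eqref{e:X}, we also have $\rho(\psi_n(x+i),\e)\lesssim\lambda^{1/2}$. Recalling \eqref{e:Gpsi}, we find an absolute constant $C_3\ge\lambda_0^{-1/2}$ with
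\[
\sup_n|QG_n(x)\e|\le C_3\kappa\lambda^{1/2},\qquad x\in X'.
\]
Choose $\lambda=\delta^2/(C_3\kappa)^2$, which is at most $\lambda_0$. Then \eqref{e:main} follows from \eqref{e:exc}.

\section{Proof of convergence and of Corollary \ref{c:main}}

For $n\ge m$, the operator $G_m^{-1}G_n$ is conjugate by $e^{imxN}$ to the partial product formed from $V_{m+1},V_{m+2},\dots$. Moreover,
\[
\rho(G_n\e,G_m\e)=|QG_m^{-1}G_n\e| .
\]
By \eqref{e:main} and the triangle inequality,
\[
\big|\{x\in I:\sup_{n,n'\ge m}\rho(G_n\e,G_{n'}\e)>2\delta\}\big|\le C\kappa^2\delta^{-2}\sum_{k>m}|QV_k\e|^2 .
\]
The supremum decreases in $m$ and tends to zero in measure. So it tends to zero almost everywhere, and the proof of Theorem \ref{t:main} is complete.

\subsection*{Part (a)}
Take $\HH=\C^2$, $\e=(1,0)$, $N=Q$ and $\zeta=e^{ix}$. Let $V_k$ be the $k$-th factor of \eqref{e:su2} at $\zeta=1$. Then $G_n$ is the matrix \eqref{e:su2}, and we have $|QV_k\e|\le|F_k|$ and $|QG_n\e|=|b_n|$. The first row of the projection onto $\C G_n\e$ is $(|a_n|^2,-a_nb_n)$. All claims follow from Theorem \ref{t:main}.

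\subsection*{Part (b)}
Constants may now depend on $D$. Order its entries as $d_1\le\dots\le d_m$, and let $\Pi_r$ be the projection onto the first $r$ coordinates. The matrix $D$ is a linear combination of $\Id$ and of those $\Pi_r$ for which $\gamma:=d_{r+1}-d_r$ is positive. It suffices to prove \eqref{e:akns} with $G\Pi_rG^{-1}-\Pi_r$ in place of $GDG^{-1}-D$ for such $r$.

Let $\HH=\bigwedge^r\C^m$, and let $\e$ be the wedge product of the first $r$ basis vectors. Then
\[
\textstyle\bigwedge^re^{ixD}=e^{ix(d_1+\dots+d_r)}e^{i\gamma xN},
\]
where $N$ satisfies \eqref{e:N} with $\kappa$ depending only on $D$. Let $W$ be unitary, and let $\theta_1,\dots,\theta_r$ be the principal angles between the ranges of $\Pi_r$ and $W\Pi_rW^{-1}$. Then
\[
\|W\Pi_rW^{-1}-\Pi_r\|^2=\max_i\sin^2\theta_i\le1-\prod_i\cos^2\theta_i=\big|Q\,{\textstyle\bigwedge^r}W\e\big|^2 .
\]

Suppose first that $V$ is continuous with compact support. For $h>0$, let
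\[
G^h_n(x)=\prod_{k=1}^ne^{-ikhxD}e^{hV(kh)}e^{ikhxD}.
\]
Apply \eqref{e:main} to $V_k=\bigwedge^re^{hV(kh)}$, in the variable $\gamma hx$. As $|QV_k\e|\le rh\|V(kh)\|$, the set of $|x|\le(\gamma h)^{-1}$ with
\[
\sup_n\|G^h_n\Pi_r(G^h_n)^{-1}-\Pi_r\|>\delta
\]
has measure at most $C\delta^{-2}\sum_kh\|V(kh)\|^2$. We have $G^h_n(x)\to G(t,x)$ as $h\to0$ and $nh\to t$. Fatou's lemma gives \eqref{e:akns}.

If $V$ is approximated in $L^2$, then the solutions converge at each $(t,x)$. Another application of Fatou's lemma gives \eqref{e:akns} in general. Convergence follows as above, by applying \eqref{e:akns} to the potentials $V(s+\cdot)$ and letting $s\to\infty$.

\section{Proof of Proposition \ref{p:phase}}

We use the following description of finite nonlinear Fourier series from \cite{Tsai} and \cite{AMT1}. Let $b$ lie in the span of $\zeta,\dots,\zeta^n$. Let $a$ lie in the span of $1,\zeta^{-1},\dots,\zeta^{1-n}$ and have positive constant term. If $|a|^2+|b|^2=1$ on the circle, then $(a,b)=(a_n,b_n)$ for some $F_1,\dots,F_n$, and the constant term of $a$ is $\prod_k(1+|F_k|^2)^{-1/2}$.

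Fix a small $\epsilon>0$ and a large integer $R$. Put
\[
b(\zeta)=\epsilon R^{-2}\zeta\,(1+\zeta+\dots+\zeta^{R-1})^2,\qquad f(\theta)=-\log(1-|b(e^{i\theta})|^2).
\]
Let $\widetilde f$ be the conjugate function and $a=\exp((-f+i\widetilde f\,)/2)$. By the Fej\'er--Riesz theorem, $(a,b)$ is as above with $n=2R-1$. It comes from a block of coefficients with
\[
\sum_k\log(1+|F_k|^2)=\frac1{2\pi}\int_{-\pi}^\pi f\lesssim\epsilon^2/R .
\]
We have $f\ge c\epsilon^2$ for $|\theta|\le1/R$, and
\[
f(\theta)+R^{-1}|f'(\theta)|\lesssim\epsilon^2(1+R|\theta|)^{-4},\qquad|\theta|\le\pi .
\]
Let $2/R\le\theta\le1$. In the singular integral for $\widetilde f(\theta)$, the range $|\theta'|\le\theta/2$ gives a positive contribution comparable to $\epsilon^2/(R\theta)$. The remaining range contributes $O(\epsilon^2(R\theta)^{-3})$. So for an absolute constant $C_4$,
\begin{equation}\label{e:conj}
\frac{c\epsilon^2}{R\theta}\le\widetilde f(\theta)\le C\epsilon^2,\qquad C_4/R\le\theta\le1 .
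\end{equation}

Form a string of $2R$ consecutive copies of the block, where the $q$-th copy has coefficients $F_ke^{-ik\theta_q}$ with $\theta_q=2\pi q/R$. The string has $\ell^2$ norm $O(\epsilon)$. Wherever the string is placed, the product of the factors of the $q$-th copy at $\zeta=e^{i\theta}$ has first row $(a^q,b^q)$ with
\[
a^q=a(e^{i(\theta-\theta_q)}),\qquad|b^q|=|b(e^{i(\theta-\theta_q)})| .
\]
Since $|b|$ is a trigonometric polynomial of degree $R-1$ with mean $\epsilon/R$, we have $\sum_q|b^q|=2\epsilon$. First rows multiply according to
\[
(a,b)(a',b')=(aa'-b\overline{b'},\ ab'+b\overline{a'}).
\]
By induction, the product over any run of consecutive copies has upper right entry of modulus at most $2\epsilon$, and upper left entry $(1+O(\epsilon^2))\prod_qa^q$.

For each $\theta$, there is a run along which $\theta-\theta_q$ passes, modulo $2\pi$, through $[C_4/R,1]$ in steps of length $2\pi/R$. By \eqref{e:conj}, the arguments $\widetilde f(\theta-\theta_q)/2$ of the corresponding $a^q$ are positive and $O(\epsilon^2)$. Their sum exceeds one if $R$ is large enough in terms of $\epsilon$. On some initial part of the run, their sum therefore lies in $[1,2]$. The matrix product over this part has distance at least $c$ from $\Id$.

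Finally, concatenate such strings for a summable sequence of small values of $\epsilon$. The resulting $F$ belongs to $\ell^2$. At every point of the circle there are arbitrarily large $m<n$ with $\|G_n-G_m\|=\|G_m^{-1}G_n-\Id\|\ge c$. This proves the proposition.

\end{document}
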